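# A Noetherian Ring with the Spectrum of a Variety is a Ring of Functions on that Variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a normal domain of dimension at least two, finitely generated over a field $k$ that is not algebraic over a finite field. We show that every poset isomorphism between $\operatorname{Spec}(B)$ and the spectrum of an arbitrary Noetherian ring $R$ is induced by a ring homomorphism from $R$ to the perfection of $B$. If $k$ has finite transcendence degree and $R$ is a normal domain, this homomorphism is an isomorphism of perfections. In particular, $\mathbb Q[x,y]$ is the only normal Noetherian domain with its spectrum.

## 1. Introduction

The prime ideals of a commutative ring form a partially ordered set, and in general this set says very little about the ring. Hochster [11] showed in 1969 that a poset which is the spectrum of some ring is the spectrum of an algebra over any field one likes. Kaplansky had asked, around 1950, which posets are spectra of *Noetherian* rings (see the survey [17]). Like every realization problem, his question has two halves: when does a realization exist, and what are all the realizations?

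The known results suggest that Noetherian rings are very flexible too. Heitmann [9] placed every finite poset, as a saturated subset, in the spectrum of a Noetherian domain. Colbert and Loepp [7] showed that the domain can be taken to be a unique factorization domain, or to be quasi-excellent. R. Wiegand [16] proved that $\mathbb Z[x]$ has the same spectrum as every two-dimensional affine domain over an algebraic extension of a finite field. He also proved that the spectrum of $\mathbb Q[x,y]$ is different. The problem of describing the Noetherian rings that share the spectrum of $\mathbb Q[x,y]$ is the motivation for Colbert's paper [6].

In this article, we solve that problem, and we solve it for every normal affine variety $\operatorname{Spec}(B)$ of dimension at least two over a field $k$ that is not algebraic over a finite field. Suppose for the moment that $k$ has characteristic zero. We show (Theorem 6.1) that if $R$ is *any* Noetherian domain whose spectrum is isomorphic to that of $B$, then $R$ is, in exactly one way, a subring of $B$ for which the isomorphism is contraction of primes. Nothing is assumed about $R$: it need not be normal or excellent, or contain a field. If $k$ has finite transcendence degree and $R$ is normal, then $R=B$ (Theorem 6.2). Thus the poset alone forces a normal Noetherian domain to be finitely generated over $k$. The same statements hold in positive characteristic after passing to perfections.

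The hypotheses on $k$ cannot be dropped. Wiegand's theorem rules out surfaces over algebraic extensions of finite fields; we do not treat higher dimensions over those fields. Theorem 6.2 fails for every $k$ of infinite transcendence degree (Proposition 6.3).

Although we do not characterize Noetherian spectra, uniqueness yields obstructions to existence. A Noetherian spectrum can force the characteristic of the ring, so the freedom in Hochster's theorem is lost. Moreover, gluing two countable two-dimensional Noetherian spectra along a point or a curve need not give a Noetherian spectrum (Corollary 6.4).

The closest earlier results compare two varieties. Kollár, Lieblich, Olsson, and Sawin [13, 14] proved that a homeomorphism between normal projective varieties in characteristic zero is an isomorphism of schemes in dimension at least four. They proved the same in dimension three over finitely generated fields, and in dimension at least two over uncountable fields. Castle and O'Gorman [5] treated quasi-projective varieties over uncountable algebraically closed fields of any characteristic. In those works, algebraic geometry is available on both sides of the homeomorphism. Here it is available on one side only. We take from Kollár [13] the ideas of gluing sections along reducible subvarieties and of choosing curves by Néron's specialization theorem. Recovering addition from multiplication and algebraic dependence is an idea of Bogomolov and Tschinkel [3] (see also [4]). Their theorems do not apply to our fields, so we give a separate argument.

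To illustrate the method, identify $\operatorname{Spec}(R)$ with the plane $\operatorname{Spec}(\mathbb Q[x,y])$, and let $f,g\in R$. By the principal ideal theorem, the zero sets $V(f)$, $V(g)$, and $Z=V(f-g)$ are plane curves. Choose two disjoint, sufficiently general curves $W_1$ and $W_2$. The ring $R$ contains an element $h$ equal to $f$ on $Z\cup W_1$ and to $g$ on $Z\cup W_2$. The plane curve $V(h)$ has a polynomial equation $e$. On $W_1$, this polynomial vanishes only where $f$ does. Because $W_1$ is general, a power of $e$ then agrees on $W_1$, and on $Z$, with an equation $F$ of $V(f)$. The same holds for an equation $G$ of $V(g)$. So $F=G$ on $Z$, and a congruence in the unknown ring has become a congruence between polynomials.

Section 2 collects the facts we quote. In Section 3, we make the preceding argument precise. In Section 4, we use it to transfer the multiplication of $R$, and in Section 5, we transfer the addition. The main results are proved in Section 6.

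**Notation.** Rings are commutative with identity. A variety is an integral separated scheme of finite type over a field, and a function on it is *constant* if it is algebraic over that field. A field is *locally finite* if it is algebraic over a finite field. For a domain $B$ of characteristic $p$, we put $B^{\mathrm{perf}}=\bigcup_n B^{1/p^n}$, and we identify its spectrum with that of $B$. In characteristic zero, $B^{\mathrm{perf}}=B$, and Frobenius means the identity. For an abelian group $G$, we write $G_{\mathbb Q}=G\otimes\mathbb Q$. Elements of $k(Y)^*_{\mathbb Q}$ are written multiplicatively. They have divisors with rational coefficients, and values in $k(y)^*_{\mathbb Q}$ at points $y$ where they are units. Thus "$F=1$ on $D$" means that a power of $F$ is a rational function equal to $1$ at the generic points of $D$.

## 2. Preliminaries

We begin with the arithmetic and geometric results that we use without proof. Hilbert sets are separable Hilbert sets in the sense of [8].

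**Theorem 2.1.** Let $k_1$ be an infinite finitely generated field, and let $T$ be a dense open subset of an affine space over $k_1$.

1. (Hilbert; [8, Chapters 12–13]) A finite intersection of Hilbert subsets of $T(k_1)$ is nonempty. A dominant, generically étale morphism from a variety to $T$ has irreducible fibers over a Hilbert set.
2. (Mordell–Weil, Néron; see [12]) A normal variety over $k_1$ has a finitely generated class group.
3. (Néron; [15, Chapter 9, §6]) Let $\Gamma$ be a finitely generated group of sections of an abelian scheme over $T$. For $t$ in a Hilbert set, the kernel of specialization at $t$ is a torsion subgroup of $\Gamma$.
4. (Benoist; [2]) Let $X$ be a geometrically integral projective variety of dimension $n\geq2$ over any field, and let $e\geq 2$. Outside a closed set of codimension at least $e-1$, forms of degree $e$ cut $X$ in a geometrically irreducible set of dimension $n-1$.

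We also use two standard facts. First, the units on a variety are finitely generated modulo constants. Second, two rational functions that are both constant on infinitely many prime divisors are algebraically dependent, since a dominant rational map to the plane contracts only finitely many prime divisors to points.

The next lemma says that finitely many points detect all units.

**Lemma 2.2.** Let $V$ be a variety over a field $k$ that is not locally finite. Every dense open subset of $V$ contains a nonempty finite set $P$ of closed points such that $\mathcal O(V)^*_{\mathbb Q}\to\prod_{y\in P}k(y)^*_{\mathbb Q}$ is injective.

*Proof.* Evaluation at one point is injective on constants, so its kernel has finite dimension. On a dense open set, a nonconstant unit takes all but finitely many values in $k$, and so it takes a value of infinite order. Hence we can add points until the kernel is trivial. ∎

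The following lemma gives the uniqueness statements of Section 6.

**Lemma 2.3.** Let $x,x'$ be regular functions on a variety, with $x$ nonconstant. Suppose that $Q(x')$ vanishes wherever $Q(x)$ does, for every irreducible polynomial $Q$ over the prime field. Then $x'$ is the image of $x$ under an integer power of Frobenius.

*Proof.* In characteristic zero, $x=x'$ on the infinitely many divisors $x=n$ with $n\in\mathbb Z$.

In characteristic $p$, pass to a geometric component, and let $C$ be the closure of the image of $(x,x')$ in the plane. If a point of the image has first coordinate in $\overline{\mathbb F}_p$, its second coordinate is conjugate to the first. So $C$ is an absolutely irreducible curve with infinitely many $\overline{\mathbb F}_p$-points, and it is defined over a finite field. With boundedly many exceptions, its $\mathbb F_{p^n}$-points lie on the curves $x'=x^{p^j}$ and $x=x'^{p^j}$ with $0\leq j\leq n/2$. If $C$ is none of these, Bézout's theorem bounds the number of such points by $O(np^{n/2})$. This contradicts Weil's estimate for large, sufficiently divisible $n$. ∎

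## 3. Testing and Gluing

In this section, we turn congruences in a Noetherian ring into congruences between rational functions. We first construct the curves $W_i$ of the introduction. Such a curve must recognize a divisor from its set-theoretic trace, and it must avoid a given closed set.

**Theorem 3.1** (The Test Curve Theorem)**.** Let $k_0$ be the perfect closure of an infinite finitely generated field. Let $Y$ be a smooth, geometrically integral, affine $k_0$-variety of dimension $d\geq2$, and let $N\subsetneq Y$ be closed. Let $D$ be a finite, possibly empty, union of prime divisors $D_j\not\subseteq N$. Let $P$ be a nonempty finite set of closed points outside $N\cup D$.

Then there is an irreducible closed curve $W\subseteq Y$, containing $P$ and disjoint from $N$, with the following property. If $E$ is an effective divisor with $E\cap W=D\cap W$ as sets, then there is $g\in k_0(Y)^*_{\mathbb Q}$ such that $g=1$ on $W$ and
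$$\operatorname{div}g=\sum b_jD_j-E\quad\text{on }Y\setminus N,\qquad\text{with all }b_j>0.$$

*Proof.* Let $c_i$ generate the ideal of $N$, and let $y_j$ generate the algebra $\mathcal O(Y)$. The functions $c_i$ and $c_iy_j$ map $Y$ to an affine space. They embed $U=Y\setminus N$ and send exactly $N$ to the origin. Let $\overline U$ be the normalization of the projective closure of the image. It contains $U$ as an open set. Let $\mathcal D$ consist of the closures of the $D_j\cap U$ and the prime divisors in $\overline U\setminus U$.

Fix a projective embedding of $\overline U$. All these data descend to a finitely generated field $k_1$ with perfect closure $k_0$. Class groups over $k_1$ and $k_0$ agree after tensoring with $\mathbb Q$, so we choose the curve over $k_1$.

Let $T$ be the affine space of $(d-1)$-tuples of forms of a large degree $e$ that vanish on $P$. Let $\overline W_t\subseteq\overline U$ be the zero scheme of $t\in T$. By Bertini's theorem [1], there is a dense open $T^\circ\subseteq T$ over which $\overline W_t$ is a smooth, geometrically irreducible curve meeting the members of $\mathcal D$ transversally. We may assume that it misses the singular locus, the finite fiber over the origin, the pairwise intersections of members of $\mathcal D$, and the other components of $\overline U\setminus U$.

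We claim that restriction from $\operatorname{Cl}(\overline U)$ to the Picard group of the generic curve has torsion kernel. Let $\overline U^\circ$ be the smooth locus with $P$ removed. The incidence variety $\mathcal W\subseteq\overline U^\circ\times T$ is a vector bundle over $\overline U^\circ$. Apply Theorem 2.1(4) to one form at a time. For large $e$, the scheme $\overline W_t$ is a geometrically irreducible curve outside a set of codimension greater than $d$ in $T$. The preimage of that set contains no divisor of $\mathcal W$. So every prime divisor of $\mathcal W$ that does not dominate $T$ is the zero set of a polynomial on $T$.

Now suppose that a divisor $G$ of $\overline U$ is principal on the generic curve. By the preceding paragraph, a multiple of its pullback to $\mathcal W$ is the divisor of a function. This function is a unit on the generic fiber of $\mathcal W\to\overline U^\circ$, which is an affine space. It therefore comes from $\overline U$, and the claim follows.

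Apply Theorem 2.1(2) and (3) to the classes of degree zero and the relative Jacobian. Apply Theorem 2.1(1) to the incidence varieties over the members of $\mathcal D$. We obtain $t\in T^\circ(k_1)$ such that $\operatorname{Cl}(\overline U)_{\mathbb Q}\to\operatorname{Pic}(\overline W_t)_{\mathbb Q}$ is injective and each member of $\mathcal D$ meets $\overline W_t$ in a single closed point. Put $W=\overline W_t\cap U$. This curve is closed in $Y$, because $\overline W_t$ misses the fiber over the origin.

Given $E$, the closure of $E\cap U$ meets $\overline W_t$ only in these single points. So it has the same restriction as a rational combination of the members of $\mathcal D$, in which the $D_j$ have positive coefficients. By injectivity, the difference is the divisor of some $g\in k_0(Y)^*_{\mathbb Q}$. The restriction of $g$ to $\overline W_t$ has trivial divisor, so it is constant. We divide $g$ by that constant. ∎

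We keep the following setup until the end of Section 5.

**Setup 3.2.** The field $k$ is perfect and not locally finite. The variety $Y$ is smooth, geometrically integral, and affine over $k$, of dimension at least two, with function field $L$. The ring $R$ is a Noetherian domain with fraction field $K$, and $\operatorname{Spec}(R)$ is identified with $Y$ by a homeomorphism. The residue field of $R$ at $y$ is $\kappa(y)$, and the zero set of $f\in R$ is $V(f)\subseteq Y$.

For $f\neq0$, the set $V(f)$ has pure codimension one, by the principal ideal theorem. We often use the Chinese remainder theorem and prime avoidance in the following form. An element of $R$ can be changed, without changing it on a closed set $Z$, so that it takes given values at finitely many closed points outside $Z$ and vanishes identically on none of finitely many given prime divisors not contained in $Z$.

**Theorem 3.3** (The Transfer Theorem)**.** Let $r\in\{2,3\}$, let $f_1,\dots,f_r\in R$ be nonzero, and put $H=V(f_1\cdots f_r)$. For $i\neq j$, let $Z_{ij}=Z_{ji}$ be a nonempty finite union of prime divisors, none contained in $H$, on which $f_i=f_j$. If $r=3$, assume also that

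1. no two of the sets $Z_{12},Z_{13},Z_{23}$ share a component,
2. $Z_{12}\cap Z_{13}\cap Z_{23}\subseteq H$, and
3. each component of each of these sets meets one of the other two sets at a closed point that lies outside $H$ and on no other component of its own set.

Then there are $g_i\in L^*_{\mathbb Q}$, a divisor $E$, and effective rational divisors $A_i$ with support $V(f_i)$, such that $\operatorname{div}g_i=A_i-E$ and $g_i=1$ on $Z_{ij}$ for all $j\neq i$.

*Proof.* Let $S$ be a finite set of points witnessing (3), with $S=\emptyset$ if $r=2$. Choose a subfield $k_0\subseteq k$ as in Theorem 3.1 over which $Y$, $S$, and the components of $H$ and of the $Z_{ij}$ are defined.

We choose curves $W_1,\dots,W_r$ over $k_0$ in turn. Let $N_i$ be the union of $S$, the curves $W_1,\dots,W_{i-1}$, and, if $\{i,j,l\}=\{1,2,3\}$, the set $Z_{jl}$. For each component $Z$ of $\bigcup_jZ_{ij}$, apply Lemma 2.2 to $Z\setminus(H\cup N_i)$, choosing points that lie on no other component of any $Z_{jl}$. Let $P_i$ consist of all these points and one more point outside $H$, $N_i$, and the sets $Z_{jl}$. Let $W_i$ be given by Theorem 3.1 for $N_i$, $V(f_i)$, and $P_i$. Put $X_i=W_i\cup\bigcup_jZ_{ij}$.

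Next we glue in $R$, regarding these sets as closed subsets of $Y$. Let $A$ be the reduced quotient of $R$ defining $\bigcup X_i$. It embeds in the product of the reduced quotients defining the $W_i$ and the $Z_{ij}$. Let $\gamma$ be the element of this product that equals $f_i$ on $W_i$ and on each $Z_{ij}$, and put $J=(f_1,\dots,f_r)$.

At a point outside $V(J)$, the sets $W_j$ and $Z_{jl}$ passing through the point all occur in the definition of a single $X_i$. This follows from the choice of the $N_i$ and from (2). Near such a point, $\gamma=f_i$. Since $\prod(\gamma-f_i)=0$, the module $A[\gamma]/A$ is finite, and $\gamma^r\in JA[\gamma]$. The module is supported on $V(J)$, so a power of $\gamma$ lies in $A$. Lifting this power, we get a nonzero $h\in R$ with
$$V(h)\cap X_i=V(f_i)\cap X_i\qquad(1\leq i\leq r).$$

Now $V(h)$ is a divisor on $Y$. Spread it out over a finitely generated $k_0$-subalgebra of $k$, specialize at a general closed point, and take the image in the model of $Y$ over $k_0$. The displayed equalities are constructible conditions. So we obtain an effective divisor $E$ over $k_0$ with $E\cap X_i=V(f_i)\cap X_i$ for all $i$.

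Theorem 3.1 gives $g_i$ with $g_i=1$ on $P_i$ and $\operatorname{div}g_i=A_i-E+G_i$, where $G_i$ is supported on $N_i$. For a component $Z$ of $Z_{ij}$, the function $g_i$ is a unit on $Z\setminus(H\cup N_i)$. By the choice of $P_i$, we have $g_i=1$ on $Z$.

It remains to show that $G_i=0$. Every prime divisor $G\subseteq N_i$ contains a point $y$ of some $Z_{ij}$ that lies outside $H$ and on no other prime divisor of $N_i$. For a component of $Z_{jl}$, take the point from $S$. For $G=W_j$, which occurs only on surfaces, take a point of $P_j\cap Z_{ij}$. Then $y\notin E$. If $G$ occurred in $G_i$, then $g_i$ or $g_i^{-1}$ would be regular at $y$ and vanish there. This is impossible, since $g_i=1$ on $Z_{ij}$. ∎

## 4. The Multiplication Theorem

The Transfer Theorem attaches rational functions to elements of $R$, but it does not control their multiplicities. In this section, we find pairs of elements for which the multiplicities are forced. From these we build a homomorphism $K^*\to L^*_{\mathbb Q}$.

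**Definition 4.1.** Let $(a,b)$ be a pair of nonzero elements of $R$. A *base point* is a closed point of $V(a)\cap V(b)$ that lies on no common component of $V(a)$ and $V(b)$. A *level divisor* is a prime divisor, not contained in $V(ab)$, on which $a/b$ is a root of unity. For a prime number $n$, it has *order* $n$ if $a/b$ is a root of the cyclotomic polynomial $c_n$ on it.

Suppose that $(a,b)$ has a base point $q$. Then $V(a)\neq V(b)$, so the homogenized polynomial $c_n(a,b)$ is nonzero. It vanishes at $q$, and a component of its zero set through $q$ is a level divisor. Hence level divisors of every prime order exist. Those of distinct prime orders are disjoint outside $V(ab)$, since $c_n$ and $c_m$ have no common root in any field.

**Lemma 4.2.** If $(a,b)$ has a base point, there is $\Phi\in L^*_{\mathbb Q}$ that equals $1$ on every level divisor and has divisor $A-A'$, where $A$ and $A'$ are effective with supports $V(a)$ and $V(b)$.

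*Proof.* For a nonempty finite union $Z$ of level divisors, the elements of $\mathcal O(Y\setminus V(ab))^*_{\mathbb Q}$ equal to $1$ on $Z$ form a space of finite dimension. Choose $Z$ to make the dimension least. Apply Theorem 3.3 to $a^n$ and $b^n$ for sufficiently divisible $n$, and put $\Phi=g_1/g_2$. ∎

Let $\mathcal F$ be the algebraic closure in $L$ of the field generated over $k$ by a power of $\Phi$. We call $\mathcal F$ the *pencil* of $(a,b)$. It consists of the functions that are constant on infinitely many level divisors, so it does not depend on $\Phi$. Let $C$ be its smooth projective model, and let $\pi:Y\setminus V(ab)\to C$ be the induced morphism. The generic fiber is geometrically irreducible. So all but finitely many level divisors are closures of entire fibers.

We also record the following fact.

$(*)$ *Every nonconstant $G\in\mathcal F$ has a pole along a prime divisor through each base point $q$.*

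Otherwise $G$ would be regular at $q$. By normality, $\pi$ would extend to $q$, and $\Phi$ or $\Phi^{-1}$ would be regular there. But $\Phi$ has both a zero and a pole through $q$.

Pencils already exclude mixed characteristic.

**Lemma 4.3.** The ring $R$ contains a field. If $(a,b)$ has a base point, then $(a,b)$ and $(b-a,b)$ have the same pencil.

*Proof.* Suppose that a prime number $\ell$ is a nonzero nonunit of $R$, and let $D$ be a component of $V(\ell)$. Choose $(a,b)$ with a base point so that $b=1$ on $D$, while $a$ vanishes at a point of $D$ but not on all of $D$. Then $\Phi$ is nonconstant on $D$. So there is a level divisor $D'\not\subseteq V(\ell)$, of prime order $n\neq\ell$, that is an entire fiber and meets $D$ at a point $y\notin V(ab)$.

Since $c_{n\ell}\equiv c_n^{\ell-1}\pmod\ell$, a component of $V(c_{n\ell}(a,b))$ passes through $y$. It is a level divisor, so it lies in a fiber and equals $D'$. But $c_n$ and $c_{n\ell}$ have a common root only in characteristic $\ell$. This contradiction shows that $R$ contains a field.

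The two pairs have the same base points. On a level divisor $D$ of $(b-a,b)$, the element $a/b$ satisfies a fixed polynomial over the prime field. Outside $V(ab)$, therefore, $D$ meets level divisors of $(a,b)$ of only finitely many prime orders. Thus $D$ does not dominate $C$. So $\Phi$ is constant on infinitely many level divisors of $(b-a,b)$. ∎

**Definition 4.4.** A *simple pair* is a pair $(a,b)$ with two marked base points, one lying on exactly one component of $V(a)$ and the other on exactly one component of $V(b)$.

If $f,g\in R$ do not vanish at the marked points, then $(fa,gb)$ is again simple.

**Lemma 4.5.**

1. For every closed $Z\subsetneq Y$, there is a simple pair $(a,b)$ with $a=b=1$ on $Z$.
2. Let $(a,b)$ be simple, and let $\Phi$ be as in Lemma 4.2. Suppose that $\Phi'\in\mathcal F^*_{\mathbb Q}$ equals $1$ on some level divisor and that, near the marked points, its divisor has the form given in Lemma 4.2. Then $\Phi'$ is a positive rational power of $\Phi$.

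*Proof.* (1) We choose four elements equal to $1$ on $Z$, no two of whose zero sets share a component. First choose nonunits $a_1,b_1$. Take closed points $q\in V(a_1)$ and $q'\in V(b_1)$, each on only one component of $V(a_1b_1)$. Choose $a_2$ vanishing at $q'$ but not at $q$, and $b_2$ vanishing at $q$ but not at $q'$. Then $(a_1a_2,b_1b_2)$ is simple.

(2) Let $\beta\in C$ be a closed point. Applying $(*)$ to a function whose only pole is $\beta$, we see that some prime divisor through each marked point lies over $\beta$. So $\Phi'$ has only one zero on $C$, namely the image of the component of $V(a)$ through the first marked point. Likewise, it has only one pole. The same is true of $\Phi$, so their divisors on $C$ are positively proportional. The remaining constant factor is trivial, since both equal $1$ on a level divisor. ∎

For a simple pair, we write $\Phi(a,b)$ for the function of Lemma 4.2, which is now defined up to positive powers. By Lemma 4.5, multiplying both $a$ and $b$ by an element that does not vanish at the marked points does not change it. The case $r=3$ of the Transfer Theorem relates these functions.

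**Lemma 4.6.** Suppose that $(f_1,f_2)$, $(f_2,f_3)$, and $(f_1,f_3)$ are simple pairs whose pencils are not all equal. Then
$$\Phi(f_1,f_3)=\Phi(f_1,f_2)^\lambda\,\Phi(f_2,f_3)^\mu$$
for some positive rational numbers $\lambda,\mu$.

*Proof.* Put $Y^\circ=Y\setminus V(f_1f_2f_3)$. Divide the prime numbers into three infinite sets, one for each pair. For each pair, choose infinitely many level divisors that have orders in its set and are entire fibers on $Y^\circ$. We may take these three families to be disjoint.

If two pencils differ, the image of $Y^\circ$ in the product of their curves contains a dense open set. So, after discarding finitely many divisors, each member of one family meets all but boundedly many members of the other in $Y^\circ$.

Let $Z_{ij}$ be a large finite union from the family of $(f_i,f_j)$. Conditions (1) and (3) of Theorem 3.3 then hold. Condition (2) holds because, for distinct primes $n,m,l$, a root of $c_n$ times a root of $c_m$ is never a root of $c_l$. Since units have finite rank modulo constants, we may also assume that every element of $\mathcal O(Y^\circ)^*_{\mathbb Q}$ equal to $1$ on $Z_{ij}$ lies in the pencil of $(f_i,f_j)$.

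Apply Theorem 3.3 to a common power of the $f_i$. By Lemma 4.5, $g_i/g_j$ is a positive power of $\Phi(f_i,f_j)$ for $i<j$. Finally, $g_1/g_3=(g_1/g_2)(g_2/g_3)$. ∎

**Theorem 4.7** (The Multiplication Theorem)**.** There is a homomorphism $\psi:K^*\to L^*_{\mathbb Q}$ such that

1. for nonzero $f\in R$, the divisor of $\psi(f)$ is effective with support $V(f)$, and
2. if $f,g\in R$ have the same nonzero value at $y\in Y$, then $\psi(f)$ and $\psi(g)$ have the same value at $y$.

*Proof.* For a simple pair $u=(a,b)$, let $D_u$ be the component of $V(a)$ through the first marked point. Let $M_u$ be the set of elements of $R$ that vanish at neither marked point. For $f\in M_u$, normalize $\Phi(fa,b)$ to have order one along $D_u$, and put
$$\psi_u(f)=\Phi(fa,b)/\Phi(a,b).$$

Let $v=(a',b')$ be a simple pair *disjoint* from $u$, meaning that $V(ab)\cap V(a'b')=\emptyset$. Let $f,g\in M_u\cap M_v$. We apply Lemma 4.6 to $(fgaa',\,gba',\,bb')$. The pencils are not all equal, by $(*)$, since $\Phi(ga',b')$ is a unit at the marked points of $u$. Comparing orders along $D_u$ and $D_v$ gives
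$$\Phi(fgaa',bb')=\Phi(fa,b)\,\Phi(ga',b')^{\lambda(fg)}.$$
Here the left side is normalized along $D_u$, and $\lambda(fg)>0$ is its order along $D_v$. The left side depends only on the product $fg$. Comparing with the factorization $fg\cdot1$, we get
$$\psi_u(fg)=\psi_u(f)\,\psi_v(g)^{\lambda(fg)}.\tag{4.1}$$
In particular, $\psi_u(g)=\psi_v(g)^{\lambda(g)}$. Exchanging $f$ and $g$ in (4.1) yields
$$\psi_v(f)^{\lambda(f)-\lambda(fg)}=\psi_v(g)^{\lambda(g)-\lambda(fg)}.\tag{4.2}$$

Suppose that $g$ vanishes on a prime divisor not contained in $V(fa'b')$. Taking orders along it in (4.2) gives $\lambda(fg)=\lambda(g)$. Hence $\psi_u(fg)=\psi_u(f)\psi_u(g)$, and $\lambda(f)=\lambda(g)$ unless $\psi_v(f)=1$.

One $g$ serves for any finite set of elements $f$. So $\psi_u$ is a fixed positive power of $\psi_v$ on $M_u\cap M_v$. Moreover,
$$\psi_u(ff')\psi_u(g)=\psi_u(ff'g)=\psi_u(f)\psi_u(f'g)=\psi_u(f)\psi_u(f')\psi_u(g).$$

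By Lemma 4.5(1), we can choose $v$ disjoint from any given proper closed set. It follows that $\psi_u$ is multiplicative on all of $M_u$, and that any two of the maps $\psi_u$ are positive powers of each other on their common domain.

Now take $v$ disjoint from $V(fab)$. The divisor of $\psi_u(f)$ is supported on $V(fab)$. That of $\psi_v(f)$ is supported on $V(fa'b')$ and is positive along $V(f)$. So $\psi_u$ satisfies (1).

Rescale each $\psi_u$ to agree with one fixed $\psi_{u_0}$. Any three of the sets $M_u$ contain a common nonunit, so the rescaled maps agree wherever two are defined. Any two nonzero elements lie in a common $M_u$. Thus the maps define a homomorphism $\psi$ satisfying (1).

For (2), first let $(c,d)$ be simple, and choose $u=(a,b)$ disjoint from it. Apply Lemma 4.6 to $(ca,da,b)$ and compare orders along $D_u$. This shows that $\psi(c/d)$ is a power of $\Phi(c,d)$. So $\psi(c/d)=1$ on every level divisor of $(c,d)$.

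Now let $f\neq g$ have the same nonzero value at $y$, and let $D$ be a component of $V(f-g)$ containing $y$. Choose a simple pair $(c,d)$ with $c=d=1$ on $D\cup V(fg)$. Then $D$ is a level divisor of both simple pairs $(c,d)$ and $(fc,gd)$. So $\psi(f/g)=1$ on $D$, and hence at $y$. ∎

## 5. Recovering Addition

We now show that a power of $\psi$ comes from an embedding of fields. We first show that the relation between $\psi(x)$ and $\psi(1-x)$ does not depend on $x$. We then identify this relation by taking leading terms along a divisor.

For each $y\in Y$, Theorem 4.7 gives a homomorphism $\psi_y:\kappa(y)^*\to k(y)^*_{\mathbb Q}$. At the generic point it is $\psi$. We say that $x\in\kappa(y)^*$ is *varying* if $\psi_y(x)$ is nonconstant. A *lift* of $\psi_y(x)$ is an element of $\overline{k(y)}^*$ that represents it. Lifts exist and are unique up to roots of unity. For $x\neq0,1$, let $\mathcal G(x)$ be the set of loci in $\mathbb A^2_k$ of the pairs $(\alpha,\alpha')$, where $\alpha$ lifts $\psi_y(x)$ and $\alpha'$ lifts $\psi_y(1-x)$.

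**Lemma 5.1.** For $y\in Y$ and $x\in\kappa(y)\setminus\{0,1\}$, the element $x$ is varying if and only if $1-x$ is. In that case, $\mathcal G(x)$ is a set of curves that depends on neither $x$ nor $y$.

*Proof.* Two sets $\mathcal G(x)$ that meet are equal. Indeed, an isomorphism between the fields generated by two pairs of lifts extends to their algebraic closures.

Suppose that $x\in K$ and that $x$ and $1-x$ are units of $R_y$. A place of $\overline L$ over $y$ carries lifts onto lifts. So each member of $\mathcal G(x(y))$ is contained in a member of $\mathcal G(x)$, and the two sets are equal if their members have the same dimension.

Call $x\in K$ *good* if $x=a/b$ for a pair with a base point. Then $\psi(x)$ is nonconstant and equals $1$ on the level divisors, so it lies in the pencil. By Lemma 4.3, the nonconstant function $\psi(1-x)$ lies in the same pencil. Hence $\mathcal G(x)$ consists of curves that dominate both axes.

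A good element can be given any nonzero value at a nongeneric point, or any two nonzero values at the generic points of two prime divisors. To do so, write a fraction with these values, and change its numerator and denominator to create a base point elsewhere.

Given two good elements, choose distinct prime divisors on which they remain varying, and a third good element that agrees with them there. This shows that $\mathcal G(x)$ is the same for all good $x$. The lemma follows for every nongeneric $y$.

Finally, let $x\in K\setminus\{0,1\}$. If $\psi(x)$ and $\psi(1-x)$ were algebraically independent, then on a general fiber component of the first, the second would be nonconstant. This contradicts the nongeneric case. So either both are constant, or the loci are curves. In the second case, restrict to a prime divisor on which the loci are still curves. ∎

It follows that $0$ and the nonvarying elements form a subfield $\kappa_0(y)$ of $\kappa(y)$.

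**Lemma 5.2.** After $\psi$ is replaced by a positive rational power, the line $\alpha+\alpha'=1$ belongs to $\mathcal G(x)$ for every varying $x$.

*Proof.* Let $y$ be the generic point of a prime divisor with $\kappa_0(y)\neq\kappa(y)$. Let $\mathfrak m$ be the maximal ideal of $R_y$, and let $w$ extend $\operatorname{ord}_y$ to $\overline L$. For $x\in\mathfrak m$, let $1+\delta(x)$ be the unique lift of $\psi(1-x)$ with $w(\delta(x))>0$. The map $1-x\mapsto1+\delta(x)$ is multiplicative.

Fix an equation $\Gamma$ of one of the curves in Lemma 5.1. For nonzero $x\in\mathfrak m$, we have
$$\Gamma\bigl(\alpha,\zeta(1+\delta(x))\bigr)=0$$
for a lift $\alpha$ of $\psi(x)$ and a root of unity $\zeta$. Since $w(\alpha)>0$, we have $\Gamma(0,\zeta)=0$, so only finitely many $\zeta$ occur. Also $\delta(x)\neq0$, since $1-x$ is varying. The Newton polygons of these finitely many equations give, modulo roots of unity,
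$$\delta(x)=c_x\,\psi(x)^{r_x}(1+\varepsilon),\qquad w(\varepsilon)>0,$$
where $(c_x,r_x)$ lies in a fixed finite subset of $\overline k^*\times\mathbb Q_{>0}$.

Choose $x_0$ with $r=r_{x_0}$ least. For $u\in R_y$, let $\eta(u)$ be the residue of $\delta(x_0u)/\delta(x_0)$. By the minimality of $r$, this residue is defined, and it is zero for $u\in\mathfrak m$. For $u,u'\in R_y$, there is $u''\in\mathfrak m$ with
$$(1-x_0u)(1-x_0u')=\bigl(1-x_0(u+u')\bigr)(1-x_0u'').$$
So $\eta$ induces an additive map $\kappa(y)\to\overline{k(y)}$, with $\eta(1)=1$. When $\eta(u)\neq0$, it equals $\psi_y(u)^r$ up to a root of unity and one of finitely many constants.

We claim that $\eta$ is injective. Suppose that $\eta(h)=0$ with $h\neq0$. If $\eta(u)\neq0$, then $\eta(u+h)=\eta(u)$. So $(u+h)/u\in\kappa_0(y)$, and $u\in\kappa_0(y)h$. The complement of a proper subgroup generates the group, so $\kappa(y)=\kappa_0(y)h$. This contradicts the choice of $y$.

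Next fix $z\neq0$, and put $\rho(u)=\eta(zu)/\bigl(\eta(z)\eta(u)\bigr)\in\overline k^*$. If $u/u'$ is varying, then $\eta(u)$ and $\eta(u')$ are linearly independent over $\overline k$. Additivity then gives $\rho(u)=\rho(u+u')=\rho(u')$. Any two nonzero elements are related in this way, either directly or through a third. So $\rho=\rho(1)=1$, and $\eta$ is an embedding of fields.

Now $u\mapsto\eta(u)/\psi_y(u)^r$ is a homomorphism with finite image in the torsion-free group $\overline k^*_{\mathbb Q}$, so it is trivial. Replace $\psi$ by $\psi^r$, which still satisfies Theorem 4.7. Then $\eta(u)$ and $\eta(1-u)$ are lifts with sum $1$. The result follows from Lemma 5.1. ∎

**Theorem 5.3** (The Addition Theorem)**.** In Setup 3.2, there is an injective ring homomorphism $\theta:R\to\mathcal O(Y)^{\mathrm{perf}}$ such that $\theta(f)$ has zero set $V(f)$ for every $f\in R$.

*Proof.* Normalize $\psi$ as in Lemma 5.2. For varying $x\in K$, there is a lift $\theta(x)$ of $\psi(x)$ such that $1-\theta(x)$ lifts $\psi(1-x)$. It is unique, because $1$ and $\theta(x)$ are linearly independent over $\overline k$. By uniqueness, it is fixed by $\operatorname{Aut}(\overline L/L)$, so it lies in $L^{\mathrm{perf}}$. Note that $\theta(1-x)=1-\theta(x)$.

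Call $x$ and $z$ *independent* if $\psi(x)$ and $\psi(z)$ are algebraically independent over $k$. In that case, put $\alpha=\theta(x)$ and $\beta=\theta(z)$. For roots of unity $\zeta,\zeta'$, we have
$$\theta(x/z)=\zeta\frac{\alpha}{\beta},\qquad \theta\Bigl(\frac{1-x}{1-z}\Bigr)=\zeta'\frac{1-\alpha}{1-\beta}.$$
Since
$$z\Bigl(1-\frac xz\Bigr)=z-x=-(1-z)\Bigl(1-\frac{1-x}{1-z}\Bigr),$$
both $\beta-\zeta\alpha$ and $1-\beta-\zeta'(1-\alpha)$ lift $\psi(z-x)$. They are therefore proportional, which forces $\zeta'=1$ and $\zeta=1$. Applying this to $xz$ and $z$, we get $\theta(xz)=\theta(x)\theta(z)$ for independent $x,z$.

Now suppose only that $x$, $x'$, and $xx'$ are varying. Choose a nonzero $z\in R$ vanishing on a prime divisor on which all three remain varying. The pairs $(xx',z)$, $(x,x'z)$, and $(x',z)$ are then independent. Hence
$$\theta(xx')\theta(z)=\theta(xx'z)=\theta(x)\theta(x')\theta(z).$$

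For nonvarying $x\neq0$, define $\theta(x)=\theta(xz)/\theta(z)$ with $z$ varying. Two choices $z,z'$ give the same value if $zz'$ is varying, since $\theta(xz)\theta(z')=\theta(xzz')=\theta(xz')\theta(z)$. Otherwise we compare each with $z^2$. Thus $\theta(xz)=\theta(x)\theta(z)$ whenever $z$ and $xz$ are varying. The last display now holds for all $x,x'\in K^*$ and suitable $z$, so $\theta$ is multiplicative.

Put $\theta(0)=0$. If $x/x'$ is varying, applying $\theta(t)+\theta(1-t)=1$ to $t=x/(x+x')$ gives $\theta(x+x')=\theta(x)+\theta(x')$. If $x/x'$ is not varying, choose $z$ with $z/x$ varying. Then
$$\theta(x+x')+\theta(z)=\theta(x+x'+z)=\theta(x)+\theta(x')+\theta(z).$$
So $\theta:K\to L^{\mathrm{perf}}$ is an embedding of fields. As $\theta(f)$ lifts $\psi(f)$, Theorem 4.7(1) completes the proof. ∎

## 6. The Main Results

We now drop Setup 3.2 and prove our two main results, Theorems 6.1 and 6.2. Throughout this section, $k$ is a field that is not locally finite, and $B$ is a normal domain of dimension at least two that is finitely generated over $k$.

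**Theorem 6.1.** Let $R$ be a Noetherian ring, and let $\varphi:\operatorname{Spec}(B)\to\operatorname{Spec}(R)$ be a poset isomorphism. Then $\varphi$ is induced by a ring homomorphism $\theta:R\to B^{\mathrm{perf}}$. The kernel of $\theta$ is the nilradical of $R$, and $\theta$ is unique up to an integer power of Frobenius.

*Proof.* Since both rings are Noetherian, $\varphi$ is a homeomorphism. We may assume that $R$ is a domain. Replace $B$ by the normalization of $(B\otimes_kk^{\mathrm{perf}})_{\mathrm{red}}$, and $k$ by the field of constants of that ring. This changes neither $B^{\mathrm{perf}}$ nor the spectrum. So we may assume that $k$ is perfect and $B$ is geometrically integral.

We prove uniqueness first. If $\theta$ and $\theta'$ both induce $\varphi$, Lemma 2.3 shows that $\theta'(f)$ is a Frobenius twist of $\theta(f)$ whenever $\theta(f)$ is nonconstant. If $\theta(f)$ and $\theta(g)$ are algebraically independent over $k$, considering $fg$ shows that the two twists agree. Any two nonconstant values of $\theta$ are independent of a common third: take $g$ vanishing on a prime divisor on which both remain nonconstant. Since such elements $f$ generate $R$ additively, uniqueness follows.

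Now let $D$ be a prime divisor of $\operatorname{Spec}(B)$. Its generic point has a smooth affine neighborhood. This contains a neighborhood $Y_D$ of the form $\varphi^{-1}(\operatorname{Spec}R[1/s])$. The complement of $Y_D$ has pure codimension one, so $Y_D$ is affine as well. Theorem 5.3 gives an embedding $R[1/s]\to\mathcal O(Y_D)^{\mathrm{perf}}$ that induces $\varphi$ on $Y_D$.

By uniqueness on intersections, these embeddings agree up to Frobenius. Let $\theta$ be one of them. For nonzero $f\in R$ and every $D$, the order of $\theta(f)$ along $D$ is nonnegative, and it is positive exactly when $f$ vanishes on $\varphi(D)$. Since $B$ is normal, $\theta(f)\in B^{\mathrm{perf}}$, and its zero set is $\varphi^{-1}(V(f))$. So $\theta$ induces $\varphi$. ∎

Our second main result identifies the ring itself.

**Theorem 6.2.** Suppose that $k$ has finite transcendence degree over its prime field. If the ring $R$ in Theorem 6.1 is a normal domain, then $\theta$ induces an isomorphism $R^{\mathrm{perf}}\cong B^{\mathrm{perf}}$. In characteristic zero, therefore, $B$ is the only normal Noetherian domain with its spectrum.

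*Proof.* Regard $R$ as a subring of $B^{\mathrm{perf}}$. Let $K$ and $L$ be the fraction fields of $R$ and $B$, and let $F$ be the prime field.

We use the following source of valuations. Let $b\in\overline L$ be transcendental over each of two subfields $M_1,M_2$, and let $S\subseteq\overline L$ be finite. Choose a regular, finitely generated $F$-algebra $A\subseteq\overline L$ that contains $b$, $S$, and transcendence bases $\tau_i$ of the fields $M_i$ over $F$. After localizing, $A$ is flat over both rings $F[b,\tau_i]$. So, for irreducible $Q\in F[T]$, every minimal prime of $Q(b)A$ contracts to zero in $F[\tau_i]$. Its valuation extends to a valuation $v$ of $\overline L$ that is trivial on $M_1$ and $M_2$, nonnegative on $S$, and positive on $Q(b)$.

We first show that $\overline L$ is algebraic over $K$. Suppose not. A group is not the union of two proper subgroups, so some $b\in B$ is transcendental over both $K$ and $k$. Let $S$ generate $B$ over $k$, and choose $Q$ such that $Q(b)$ is not a unit of $A$. The center of $v$ on $B$ is a nonzero prime that contracts to zero in $R$. This contradicts the injectivity of $\varphi$.

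Next let $\sigma\in\operatorname{Aut}(\overline L/K)$, and let $b\in B$ be transcendental over both $k$ and $\sigma(k)$. Let $S$ consist of generators of $B$, their images under $\sigma$, and $\sigma(b)$. For each $v$ as above, the centers of $v$ and $v\circ\sigma$ on $B$ have the same contraction to $R$. So they are equal, and $v(Q(\sigma b))>0$.

By Lemma 2.3, applied to $\operatorname{Spec}(A)$, the element $\sigma(b)$ is a Frobenius twist of $b$. The $\sigma$-orbit of $b$ is finite, so $\sigma(b)=b$. The elements $b$ considered form the complement of two subgroups of infinite index in $B$, so they generate $B$. Hence every $\sigma$ fixes $L$, and $K^{\mathrm{perf}}=L^{\mathrm{perf}}$.

For each height one prime $\mathfrak p$ of $B$, the rings $R_{\varphi(\mathfrak p)}^{\mathrm{perf}}\subseteq B_{\mathfrak p}^{\mathrm{perf}}$ are rank one valuation rings of this field, so they are equal. Intersecting over all $\mathfrak p$ gives $R^{\mathrm{perf}}=B^{\mathrm{perf}}$. ∎

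Over larger fields, proper subrings do occur. We construct them by closing up ideals, as in Heitmann [10] and Colbert and Loepp [7].

**Proposition 6.3.** Suppose that $k$ has infinite transcendence degree over its prime field. Then $B$ has a normal Noetherian subring $R$ such that contraction is a poset isomorphism $\operatorname{Spec}(B)\to\operatorname{Spec}(R)$ and $B$ is not algebraic over $R$.

*Proof.* Fix a transcendental $\tau\in k$, and let $\nu=|B|$, which is the transcendence degree of $k$. Starting from the prime field, we build a chain of subfields of $\operatorname{Frac}(B)$ of length $\nu$. We adjoin finitely many elements at each step, and we keep $\tau$ transcendental. Given $u$ and $m\neq0$ in $B$, we may always adjoin $u+cm$ for some $c\in k^*$. Indeed, it suffices to take $c$ transcendental over the current field with $\tau,u,m$ adjoined.

There are two kinds of tasks.

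1. Given a nonzero prime $(p_1,\dots,p_n)$ of $B$, adjoin elements $c_ip_i$ with $c_i\in k^*$.
2. Given a relation $g=\sum_{i=1}^n b_if_i$ in $B$, with $f_n\neq0$ and with $g$ and the $f_i$ in the current field, adjoin elements $b_i+c_if_n$ for $i<n$. The remaining coefficient $b_n-\sum_{i<n}c_if_i$ of the new relation then lies in the new field.

List all primes and relations so that each appears cofinally. Let $K$ be the union of the chain, and put $R=K\cap B$.

The ring $R$ is normal, and $\tau$ is transcendental over it. By (2), we have $IB\cap R=I$ for every finitely generated ideal $I$ of $R$. So $R$ is Noetherian, and contraction is onto. By (1), every prime of $B$ is extended from its contraction, so contraction is a poset isomorphism. ∎

Finally, we return to the existence half of Kaplansky's question. Each poset below is countable and two-dimensional, and its two irreducible components are spectra of regular rings. By [7], each of its finite subposets is isomorphic to a saturated subset of the spectrum of a Noetherian unique factorization domain.

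**Corollary 6.4.**

1. The poset obtained by identifying a maximal element of $\operatorname{Spec}(\mathbb Q[x,y])$ with a maximal element of $\operatorname{Spec}(\mathbb F_p(t)[x,y])$ is not the spectrum of a Noetherian ring.
2. Glue two copies of $\operatorname{Spec}(\mathbb Q[x,y])$ along the line $V(y)$, using a permutation of its closed points. Of the $2^{\aleph_0}$ permutations, only countably many give the spectrum of a Noetherian ring.

*Proof.* Suppose that $R$ is a Noetherian ring with the given spectrum. Apply Theorem 6.1 to the quotients of $R$ by its two minimal primes.

In (1), the residue field at the common point would have characteristic both $0$ and $p$.

In (2), the quotient $A$ of $R$ by the prime of the common line has two embeddings in $\mathbb Q[x]$. Each induces a bijection of spectra, and together they determine the permutation. Since all its residue fields have characteristic zero, $A$ contains $\mathbb Q$. Every $\mathbb Q$-subalgebra of $\mathbb Q[x]$ is finitely generated. So there are only countably many possibilities for $A$ and its two embeddings. ∎
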